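\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bG}{\mathbf G}
\newcommand{\bA}{\mathbf A}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bs}{\backslash}
\newcommand{\m}{\mathrm m}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\reg}{reg}

\begin{document}
\title[Subconvex density]{A subconvex density theorem for uniform arithmetic lattices}
\author{Claude}
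\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Sarnak--Xue density conjecture, with a power saving over the conjectured exponent, for the principal congruence subgroups of any anisotropic simply connected simple group over a number field. The result holds at every level and for spherical and non-spherical representations. It follows from an asymptotic evaluation of the trace formula for test functions supported beyond the Sarnak--Xue radius.
\end{abstract}
\maketitle

\section*{Introduction}
Let $\bG\subset \mathrm{GL}_N$ be a simply connected, absolutely almost simple, anisotropic group over a number field $F$, such that $G=\bG(F\otimes\R)$ is not compact. For an ideal $\fa$ of the ring of integers $\OO$, let $\Gamma(\fa)$ be the principal congruence subgroup of $\Gamma=\bG(\OO)$, and put $V=\vol(\Gamma(\fa)\bs G)$. Up to commensurability, isogeny and compact factors, every irreducible uniform arithmetic lattice is such a $\Gamma$.

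For $\pi\in\hat G$ let $\m(\pi,\Gamma(\fa))$ be its multiplicity in $L^2(\Gamma(\fa)\bs G)$, and let $p(\pi)$ be the infimum of the $p\ge2$ for which its $K$-finite matrix coefficients lie in $L^p(G)$. For $\fB\subset\hat G$ write $\m(\fB,\Gamma(\fa))$ for the sum of the multiplicities and $p(\fB)=\inf_\fB p(\pi)$. The density conjecture, which goes back to Sarnak and Xue \cite{SX}, predicts for compact $\fB$ that
\begin{equation}\label{e:SX}
\m(\fB,\Gamma(\fa))\ll_{\fB,\eps}V^{2/p(\fB)+\eps}.
\end{equation}
This is a convexity bound: it interpolates between the tempered spectrum and the trivial representation.

Sarnak and Xue treated $\mathrm{SL}_2(\R)$ and $\mathrm{SL}_2(\mathbb C)$. For products of these groups, Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c \cite{FHMM} obtained spherical bounds that are uniform in the lattice and the spectral parameters. Kelmer \cite{Kel} obtained uniformity in the spectral parameters for all representations of $\mathrm{PSL}_2(\R)^d$. The spherical case for $\mathrm{SL}_n(\mathbb Z)$ and some of its inner forms is treated in \cite{AB,ABN}, and cohomological representations of unitary groups in \cite{MS}. The relation of \eqref{e:SX} to lattice point counting is studied in \cite{GK,Lut}. We know of no published proof of \eqref{e:SX} for general $\bG$.

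For cusp forms on $\mathrm{GL}_n$ one can go beyond convexity \cite{Iw,Bl,ABN}, since the Kuznetsov formula does not see the trivial representation. A compact quotient has no such formula, and the trivial representation has to be removed from the Selberg trace formula by hand. We do this for every $\bG$.

\begin{thm}\label{t:1}
There is $\delta=\delta(\bG)>0$ such that for every compact set $\fB\subset\hat G$ of nontrivial representations with $p(\fB)>2$, and every nonzero ideal $\fa$,
$$\m(\fB,\Gamma(\fa))\ll_{\fB,\eps}V^{\frac2{p(\fB)}-\delta\left(1-\frac2{p(\fB)}\right)+\eps}.$$
\end{thm}

To state the result behind this, let $|g|$ be the value of the half sum of the positive roots on the Cartan projection of $g$. The ball $B_T=\{|g|\le T\}$ has volume $e^{2T+o(T)}$. Let $\Xi$ be the Harish-Chandra function. Call $f\in C_c^\infty(G)$ \emph{$T$-admissible} if it is supported in $B_T$, and $f$ and its left and right derivatives along a fixed basis of the Lie algebra are bounded by $\Xi$. The bound \eqref{e:SX} corresponds to the estimate $O(V^{1+\eps})$ for the trace of such a function when $e^T=V$. We obtain an asymptotic formula, in a larger range.

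\begin{thm}\label{t:2}
There is $\delta=\delta(\bG)>0$ such that, if $e^T\le V^{1+\delta}$ and $f$ is $T$-admissible, then
$$\sum_{\pi\ne1}\m(\pi,\Gamma(\fa))\tr\pi(f)=Vf(1)+O(V^{1-\delta}).$$
\end{thm}

One consequence is a form of optimal lifting with no loss of $V^\eps$.

\begin{Cor}\label{c:lift}
For $R\geq1$, the proportion of classes in $\Gamma/\Gamma(\fa)$ with no representative in $B_R$ is $O(V/\vol(B_R)+V^{-\delta})$.
\end{Cor}

\begin{rem}
Theorem \ref{t:2} exhibits cancellation in the tempered spectrum. Even in type $A_1$, the Ramanujan--Selberg conjecture would bound its left side only by about $V$. On the other hand, we make no attempt at uniformity in the spectral parameters, we do not compute $\delta$, and our use of Siegel's theorem makes the implied constants ineffective.
\end{rem}

We organize the geometric side by the Steinberg base $\bG/\!\!/\bG$. Frenkel, Langlands and Ng\^o \cite{FLN} proposed to find the trivial representation as the mean value of the resulting sum. For $\mathrm{GL}_2$ such sums were evaluated by Soundararajan and Young \cite{SY} and by Altu\u{g} \cite{Alt}. The general case needs three ingredients. The first is a system of coordinates in which the level condition defines a lattice that is fine in every direction (\S\ref{s:pre}, \S\ref{s:count}). The second is a bound for normalized orbital integrals that is uniform in the prime (\S\ref{s:trace}); the general bounds of \cite{ST} lose a power of it. The third is an average of Artin $L$-functions at $1$ (\S\ref{s:avg}), where we adapt ideas from \cite{KM,LTZ,LS} in order to avoid Artin's conjecture and the Riemann hypothesis.

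\section{Preliminaries and Notation}\label{s:pre}
\subsection{Notations}
Put $q=N\fa$, so that $V\asymp q^{\dim\bG}$. We may assume that $q$ is large. Until \S\ref{s:test} we fix $0<\delta\le1$ and put $T=(1+\delta)\log V$. The letters $C$ and $\eta$ denote large and small positive constants that may change from line to line. They depend on $\bG$ but not on $\delta$, and the same holds for implied constants, which may also depend on $\eps$. We let $S$ be a sufficiently large finite set of primes, depending only on $\bG$.

The absolute root system has rank $r$, Weyl group $W$, fundamental weights $\omega_i$ numbered as in \cite{Bou}, and $n_0$ positive roots. Put $\rho=\sum\omega_i$ and $b=n_0+r$. The Galois group acts on the Dynkin diagram through $\Delta=\Gal(E/F)\subset S_3$. We call the orbits of $\Delta$ \emph{blocks}.

\subsection{The Lie group}
Fix a maximal compact subgroup $K\subset G$. The Cartan projection of $g$ is a tuple $H=(H_\iota)$ of dominant real coweights, indexed by the embeddings $\iota:F\to\mathbb C$, and $|g|=|H|=\sum_\iota\rho(H_\iota)$. This length is symmetric and subadditive, and $e^{-|g|}\le\Xi(g)\ll(1+|g|)^Ce^{-|g|}$. Let $\reg$ be the left regular representation. By \cite{CHH}, vectors in a fixed finite set of $K$-types satisfy
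\begin{equation}\label{e:CHH}
|\langle\reg(g)u,u'\rangle|\ll\Xi(g)\|u\|_2\|u'\|_2.
\end{equation}

\subsection{Conjugacy classes}
Let $\chi_i$ be the class function whose restriction to a maximal torus is the sum over the orbit $W\omega_i$. These functions are coordinates for the quotient $\chi:\bG\to\bA=\bG/\!\!/\bG$ \cite{St}. They identify $\bA(F)$ with $\prod_\beta E_\beta$, where $E_\beta/F$ is the extension of degree $|\beta|$ attached to the block $\beta$.

For $a\in\bA$ let $O_a$ be the semisimple class above $a$, and let $2n_a$ be its dimension. Put $D(a)=\prod_{\alpha(t)\ne1}(1-\alpha(t))$, where $\chi(t)=a$ and $\alpha$ runs over the roots. We call $a$ regular if $n_a=n_0$. On regular points $D$ is a polynomial. All elements of $\bG(F)$ are semisimple, since $\bG$ is anisotropic.

The eigenvalues of $\gamma\in\Gamma(\fa)$ are units congruent to $1$ modulo $\fa$, in a field of bounded degree. As $q$ is large, they generate a torsion free group. So $\langle\gamma\rangle$ is Zariski dense in a torus. \emph{The centralizer of $\gamma$ is therefore a Levi subgroup over $\bar F$, and it is proper if $\gamma\ne1$.}

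Fix a Cartan projection $H$ with $|H|=T+O(1)$, and let
$$\cR=\{a\in\bA(F\otimes\R):|\chi_i(\iota a)|\le Ce^{\omega_i(H_\iota)}\text{ for all }i,\iota\}.$$
This box has volume $\asymp e^T$. Let $\bar H$ be the average of $\sum_\iota H_\iota$ over $\Delta$, and put
$$\lambda_i=\dim\bG\cdot\omega_i(\bar H)/\rho(\bar H).$$
The side of $\cR$ in $E_\beta\otimes\R$ has volume $\asymp q^{(1+\delta)|\beta|\lambda_i}$, where $i\in\beta$.

\subsection{Coordinates}
\begin{prop}\label{p:coord}
There are an ordering $i(1),\dots,i(r)$ of the nodes, in which the blocks are intervals, and functions $y_1,\dots,y_r\in F[\bA]$, taken from a finite list, with the following properties.
\begin{enumerate}
\item The $y_k$ of a block are independent linear forms in the $\chi_i$ of that block, plus polynomials in the $\chi_i$ of earlier blocks.
\item If $d_k$ is the order of vanishing of $y_k\circ\chi$ at $1$, then the leading forms, of degrees $d_k$, generate the invariants of the Lie algebra $\mathfrak g$. In a block, all $d_k$ except possibly the first are equal to the largest one.
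\item $\ell_k:=\lambda_{i(k)}-d_k\ge\eta$ for all $k$.
\end{enumerate}
\end{prop}
Note that $\sum d_k=b$ and $\sum\ell_k=n_0$.
\begin{proof}
The $\lambda_i$ are affine functions on the simplex $\rho(\bar H)=1$. Linear inequalities can therefore be checked at the fundamental coweights, and strict inequalities hold with a uniform gap.

Let $u_1,\dots,u_r$ be formal coordinates at $\chi(1)$ whose leading forms are basic invariants of nondecreasing degrees. Suppose that the leading principal minors of the invertible matrix $(\partial\chi_{i(j)}/\partial u_k)$ at $\chi(1)$ are nonzero. Gaussian elimination gives a combination of $1,\chi_{i(1)},\dots,\chi_{i(k)}$ whose linear part starts with $u_k$. Its terms of order less than $\deg u_k$ are decomposable, so we can remove them by subtracting a polynomial in $y_1,\dots,y_{k-1}$. This produces $y_k$, with $d_k=\deg u_k$. If only the first few minors are known to be nonzero, the remaining nodes can be ordered so that all are. In each case below the $y_k$ are linear within blocks, and averaging over $\Delta$ followed by Galois descent makes them rational over $F$.

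\emph{Type $A_{n-1}$, $n\ge3$.} The sequence $\lambda_i$ is concave with mean $n+1$. At the vertices one finds
$$\lambda_i>2\min(i,n-i),\qquad \lambda_i+\lambda_{n-i}\ge\min\big(8i(1-n^{-2}),\,2n+2\big)>4i+2\quad(i<n/2).$$
Order the nodes by increasing $\lambda_i$. These inequalities give $\lambda_{i(k)}>k+1$. By concavity we may assume that the first $k$ nodes are the $k'$ leftmost and the $k-k'$ rightmost ones.

Use as coordinates the elementary symmetric functions of degrees $2,\dots,n$ in the $x_j-1$, where the $x_j$ are the eigenvalues. A null vector of the $k$-th minor is then a polynomial of degree at most $n-1-k'$ that is divisible by $(x-1)^{n-k-1}x^{k-k'+1}$. It must vanish. Thus $d_k=k+1$, and the $y_k$ are affine functions of the $\chi_i$.

\emph{Types $B_n,C_n,D_n$.} Let $x_j^{\pm1}$ be the standard eigenvalues and $z_j=x_j+x_j^{-1}-2$. Let $u_i$ be the elementary symmetric functions of the $z_j$. Away from the spin nodes, $\chi_i$ is $u_i$ plus a combination of $1,u_1,\dots,u_{i-1}$, and $\lambda_i$ is nondecreasing in $i$.

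In type $C_n$, $n\ge1$, take $y_k=u_k$ and $d_k=2k$. Concavity gives $\lambda_k\ge k\lambda_n/n\ge k(2n+1)/n>2k$.

In type $B_n$, $n\ge3$, order the nodes by increasing $\lambda_i$. Since $\chi_n^2=\sum_i4^{n-i}u_i$, the minors are nonzero wherever the spin node falls, and $d_k=2k$. At $\bar H=(1^k,0^{n-k})$ we have
$$\lambda_n=\frac{n(2n+1)}{2n-k}>2,\qquad\lambda_i=\frac{2n(2n+1)\min(i,k)}{k(2n-k)}>2i+2\quad(i<n),$$
which gives (3).

In type $D_n$, $n\ge4$, without triality, put $\sigma_\pm=\chi_n\pm\chi_{n-1}$, so that $\sigma_+^2=\sum_i4^{n-i}u_i$ and $\sigma_-^2=u_n$. Start with the two spin nodes, the one with smaller $\lambda$ first, and continue with $1,\dots,n-2$. Let $y_1$ be $\chi_{i(1)}-2^{n-1}$ for inner forms and $\sigma_+-2^n$ for outer forms. Put
$$y_2=\sigma_-,\qquad y_{i+2}=\sigma_+^2-\sum_{j\le i}4^{n-j}u_j.$$
The degrees are $2,n,4,6,\dots,2n-2$. At each vertex $\lambda_{n-1},\lambda_n>n$. The other $\lambda_i$, and the sum $\lambda_{n-1}+\lambda_n$, do not involve the last coordinate of $\bar H$. At $\bar H=(1^k,0^{n-k})$ with $k<n$ they are
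\begin{equation}\label{e:Dn}
\lambda_i=\frac{2n(2n-1)\min(i,k)}{k(2n-k-1)}>2i+2,\qquad\lambda_{n-1}+\lambda_n=\frac{2n(2n-1)}{2n-k-1}.
\end{equation}

\emph{The remaining types.} We use the following orderings, where the order inside braces is left to the elimination. The bounds for $\ell_k$ are read from the expansions of the $\omega_i$ in simple roots \cite{Bou}. Inside braces we have subtracted the largest degree. For triality forms only $\Delta$-invariant $\bar H$ occur.
\begin{center}\small
\begin{tabular}{l|l|l|l}
&nodes&$d_k$&lower bounds for $\ell_k$\\\hline
${}^{3,6}D_4$&1,3,4,2&2,4,4,6&3.6, 1.6, 1.6, 3.3\\
$G_2$&1,2&2,6&2.6, 2.4\\
$F_4$&4,1,3,2&2,6,8,12&4.5, 3.4, 5, 6.9\\
$E_6$&1,6,2,3,5,4&2,5,6,8,9,12&4.5, 1.5, 3.75, 5, 4, 7.5\\
$E_7$&7,1,2,6,\{3,5,4\}&2,6,8,10,12,14,18&5.8, 3.8, 6.7, 5.6, \{1.7, 5.4, 11.5\}\\
$E_8$&8,1,7,2,\{6,3,5,4\}&2,8,12,14,18,20,24,30&8.7, 9.1, 9.5, 11.6, \{2.3, 4.2, 12.7, 21.3\}
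\end{tabular}
\end{center}
For $D_4$ the existence of coordinates was shown above, and in the first block we may use $\chi_1+\chi_3+\chi_4-24$ and the differences of these three functions. For $G_2$ only the first minor matters, and it is positive.

In the other cases, in each degree $d$ that we need, all decomposable invariants are multiples of $h_2=|\cdot|^2$. So for $d>2$ there is, up to scaling, one harmonic $W$-invariant $h_d$, and we take it as the basic invariant. Its coefficient in $\chi_i$ is a fixed nonzero multiple of $|W\omega_i|\,h_d(\omega_i)$. One computes $h_d$ by summing the zonal harmonic of degree $d$ over the orbit $W\omega_{i(1)}$. Up to scaling the columns, the upper left corners of $(h_{d_k}(\omega_{i(j)})/|\omega_{i(j)}|^2)$ for $F_4,E_6,E_7,E_8$ are
$$\left(\begin{smallmatrix}1&1&1\\1&-4&8\\1&1&-13\end{smallmatrix}\right),\quad
\left(\begin{smallmatrix}1&5&2&10&5\\1&-5&2&10&-5\\1&0&-3&45&0\\1&4&-1&-53&-56\\1&-4&-1&-53&56\end{smallmatrix}\right),\quad
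\left(\begin{smallmatrix}1&3&3&3\\1&-2&10&-2\\1&-2&-11&28\\1&3&-11&-37\end{smallmatrix}\right),\quad
\left(\begin{smallmatrix}1&3&7&3\\1&-4&84&-88\\1&9&-279&-153\\1&-18&238&1368\end{smallmatrix}\right).$$
All their leading minors are nonzero. In type $E_6$ we have $y_2=\chi_1-\chi_6$, and $y_5$ is linear in $\chi_3,\chi_5$ for reasons of degree, so (1) also holds for outer forms.
\end{proof}

Let $U(\fa)=\prod U_\fp$ be the principal congruence subgroup in the finite adelic points of $\bG$. After multiplying the $y_k$ by a fixed integer supported on $S$, property (2) gives $y_k(U_\fp)\subset\fa^{d_k}\OO_\fp$ for all $\fp$. From now on we identify $\bA$ with affine space by means of $y$, and put
$$\Lambda=\prod_k\fa^{d_k}\subset\bA(F),\qquad\Lambda_\fp=\Lambda\otimes\OO_\fp.$$
We normalize $dy$ so that $\Lambda$ has covolume $q^b$. For $a\in\Lambda\cap\cR$, the number $D(a)$ has bounded denominator and norm $q^{O(1)}$. A product of bounded factors over the primes dividing $\fa D(a)$ is therefore $O(q^\eps)$.

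\section{Lattice point counting}\label{s:count}
\subsection{Equidistribution}
A function is \emph{constructible} if it is a sum of products of globally subanalytic functions and their logarithms. Such functions are stable under integration with parameters \cite{CM}, and they are definable in an o-minimal structure \cite{DM}. In a constructible family, the restriction to any line thus has boundedly many intervals of monotonicity. This gives the following version of Davenport's lemma (compare \cite{BW}).

\begin{lem}\label{l:equi}
Let $\Phi$ belong to a fixed constructible family and be supported in $\cR$. Let $\psi$ be a function on $\Lambda/\mathfrak m\Lambda$, where $N\mathfrak m\le q^\eta$. If $|\Phi|,|\psi|\le1$, then
$$q^b\sum_{a\in\Lambda}\Phi(a)\psi(a)=\operatorname{mean}(\psi)\int\Phi\,dy+O(e^Tq^{-\eta}).$$
In particular $\#(\Lambda\cap\cR)\asymp e^Tq^{-b}$.
\end{lem}
\begin{proof}
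Fix the coordinates preceding a block $\beta$, and let $d$ be the largest degree in $\beta$. The coordinates of $\beta$ then range over a translate of a box in $E_\beta\otimes\R$. In these coordinates $\psi$ is periodic under a fixed multiple of the ideal $\mathfrak m\fa^d\OO_{E_\beta}$. Rescale the box to have unit size. By the unit theorem, finiteness of the class group, and Proposition \ref{p:coord}(3), the ideal now has a basis of vectors of length $O(q^{-\eta})$. Summing along these vectors in turn, piecewise monotonicity allows us to replace the sum over a coset by an integral, with an error of $O(q^{-\eta})$ times the trivial bound. The integral is constructible in the earlier coordinates, so we may continue from the last block to the first.
\end{proof}

\begin{lem}\label{l:sub}
Let $Z\subset\bA$ be a locally closed subvariety of bounded complexity. Suppose that for each block $\beta$, once the earlier coordinates are fixed, the coordinates of $\beta$ on $Z$ range over a set of dimension at most $s_\beta$. Let $I$ consist of the first $s_\beta$ indices of each $\beta$. Then
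$$\#(Z\cap\Lambda\cap\cR)\ll q^{\ell(I)+O(\delta)},\qquad\ell(I)=\sum_{k\in I}\ell_k.$$
\end{lem}
\begin{proof}
A block with $s_\beta=0$ contributes $O(1)$. Otherwise split its lattice into $\asymp q^{\sum_{k\in\beta}(d-d_k)}$ cosets of the ideal used above, with $\mathfrak m=\OO$. After a translation and a multiplication by an element of $E_\beta^\times$, each coset becomes a subset of $\OO^{|\beta|}$ in a ball, with $O(q^{\lambda-d+O(\delta)})$ values for each coordinate. Here $\lambda$ is the common value of $\lambda_i$ on $\beta$. A variety of dimension $s_\beta$ and bounded degree contains $O(q^{s_\beta(\lambda-d)+O(\delta)})$ of these points. Now use Proposition \ref{p:coord}(2).
\end{proof}
Any fixed variety of dimension $s$ is a finite union of such sets with $|I|\le s$.

\subsection{Singular classes}
Let $\mathcal S$ be the set of non-regular points $\chi(\gamma)\in\cR$ with $1\ne\gamma\in\Gamma(\fa)$. In type $C_n$ we call $a\in\mathcal S$ \emph{special} if its nonzero $z_j$ are distinct. If there are $s$ of them, we let $g(a)$ be the product of $N\fp^{-1}$ over the primes $\fp\notin S$ with $\fp\nmid\fa$ and $\ord_\fp y_s(a)=1$. In all other cases put $g(a)=1$.

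\begin{prop}\label{p:sing}
We have $\sum_{a\in\mathcal S}g(a)q^{-n_a}\ll q^{-\eta+O(\delta)}$.
\end{prop}
\begin{proof}
We treat each type of centralizer separately. In most cases we find a set $I$ as in Lemma \ref{l:sub} with $\ell(I)<n_a$, and the gap is then uniform by compactness.

\emph{Type $A_{n-1}$.} Suppose there are $s+1$ distinct eigenvalues, with given multiplicities. Fixing the first $k$ coordinates fixes the power sums with nonzero exponent between $k'-k$ and $k'$. Together with the determinant, these have a Vandermonde Jacobian. The fibers therefore have dimension at most $\max(s-k,0)$, and we may take $I=\{1,\dots,s\}$. The nodes are in increasing order, so
$$\ell(I)\le s(n+1)-\sum_{k\le s}(k+1)=\sum_{k\le s}(n-k)\le n_a.$$
The last inequality is strict unless exactly one eigenvalue is repeated. That eigenvalue is then a unit of $E$ of height $q^{O(1)}$, so it takes $O(q^\eps)$ values. Once it is fixed we may omit $s$ from $I$, which saves $\ell_s$.

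In types $B,C,D$, let $s\ge1$ be the number of distinct nonzero $z_j$, and put $c=n-s$. No $z_j$ equals $-4$. Up to multiplicities, the differentials of the power sums of the $z_j$ and of $\log\prod(z_j+4)$ and $\log\prod z_j$ have entries $z_j^k$, $(z_j+4)^{-1}$ and $z_j^{-1}$. The Vandermonde argument thus justifies each choice of $I$ below.

\emph{Types $B_n$ and $C_n$.} The mean of the $\lambda_i$ is $2n+1$. With $I=\{1,\dots,s\}$,
$$\ell(I)\le s(2n+1)-s(s+1)=n^2-c^2\le n_a.$$
In type $B_n$ with $n\ge3$ the $\lambda_i$ are never all equal, so the first inequality is strict. In type $C_n$ the last inequality is strict unless $a$ is special, or $c=1$ and $y_n\ne0$. For these two cases note that $\omega_k(H_\iota)$ increases with $k$, so that $|\iota y_k|\ll e^{\omega_k(H_\iota)}$ on $\cR$.

If $c=1$ and $y_n\ne0$, then either one of $y_{n-1},y_n$ is determined by the other coordinates up to $O(1)$ choices. As $\ell_{n-1}+\ell_n\ge4$, the number of points is $\ll q^{n^2-2+O(\delta)}$, while $n_a=n^2-1$.

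If $a$ is special, the ideal $y_s\fa^{-2s}$ is nonzero of norm $\ll X=q^{\ell_s+O(\delta)}$, and each such ideal arises from $O(q^\eps)$ values of $y_s$. It is the product of a squarefree ideal of norm $g(a)^{-1}$, a powerful ideal, and an ideal supported on $\fa$ and $S$. The sum of $g(a)$ over $y_s$ is thus $O(X^{1/2}q^\eps)$, which saves $\ell_s/2$.

\emph{Type $D_n$.} By \eqref{e:Dn}, the value of $\lambda_1+\dots+\lambda_{s-1}+\frac12(\lambda_{n-1}+\lambda_n)$ at $(1^k,0^{n-k})$ is
$$\frac{n(2n-1)(s(s-1)+k)}{k(2n-k-1)}\quad(k\ge s),\qquad\frac{n(2n-1)(2s-k)}{2n-k-1}\quad(k<s).$$
Both are less than $2ns$. So the set $I=\{1\}\cup\{3,\dots,s+1\}$ has $\ell(I)<s(2n-1-s)=n_0-c(c-1)$. If $\sigma_-=0$, this $I$ is available and $n_a\ge n_0-c(c-1)$. If $\sigma_-\ne0$ and $s=1$, it is again available and $n_a=\binom n2\ge2n-2$.

Otherwise take $I=\{1,\dots,s\}$, and note that $n_a\ge n_0-\binom{c+1}2$. By \eqref{e:Dn} we have $\lambda_{n-1}+\lambda_n\le2(2n-1)$, so the mean of $\lambda_1\le\dots\le\lambda_{n-2}$ is at least $2n-1$. Hence
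$$n_0-\ell(I)=\sum_{i=s-1}^{n-2}(\lambda_i-2i-2)\ge c^2\ge\tbinom{c+1}2.$$
Equality throughout would require $\lambda_1=\lambda_2$, and also that the first $n-1$ coordinates of $\bar H$ be equal. These conditions are incompatible.

\emph{The remaining types.} If the centralizer has semisimple rank $c$, then $a$ lies on a fixed variety of dimension $r-c$. So $n_0-\ell(I)$ is at least the sum of the $c$ smallest $\ell_k$. The number $n_0-n_a$ of positive roots of the centralizer is at most $1,4,9$ for $c=1,2,3$ in type $F_4$, and at most $1,3,6,12,20,36,63$ for $c=1,\dots,7$ in the other types. The table gives a strictly larger sum, except for $c=r-1$ in types $E_6,E_7,E_8$. There $|I|\le1$, and the same expansions give $\ell_k\le11,22,54$ respectively, while $n_a\ge16,27,57$.
\end{proof}

\section{The Selberg trace formula}\label{s:trace}
\subsection{Trace formula}
For $a\in\bA(F)$ put
$$J_a(f)=\int_{\Gamma(\fa)\bs G}\sum_{\gamma\in\Gamma(\fa),\ \chi(\gamma)=a}f(x^{-1}\gamma x)\,dx,\qquad J=\sum_{a\ne\chi(1)}J_a.$$
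Then $J$ is a positive measure, only points $a\in\Lambda$ contribute, and for $f\in C_c^\infty(G)$,
\begin{equation}\label{e:trace}
\sum_{\pi\ne1}\m(\pi,\Gamma(\fa))\tr\pi(f)=Vf(1)+J(f)-\int_Gf.
\end{equation}
By strong approximation, $J_a(f)$ is the corresponding term of the adelic trace formula for $f\otimes V1_{U(\fa)}$.

At each place $v$ we use the Killing form to normalize the Haar measures on $\bG(F_v)$ and on the centralizers of semisimple elements. We use additive measures for which every $\OO_\fp$, and $\mathbb A/F$, have volume one. By the product formula these give the Tamagawa measures. In particular $V\vol(U(\fa))=1$ by \cite{K2}. Let $\mu_{a,v}$ be $|D(a)|_v^{1/2}$ times the quotient measure on $O_a(F_v)$, and let $\mu_{a,\infty}$ be the product over the infinite places.

\subsection{Orbital integrals}
Uniformly in $a$, we have
\begin{equation}\label{e:arch}
\mu_{a,\infty}(\Xi\,1_{B_{T+O(1)}})\ll T^C.
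\end{equation}
Indeed, the integrand has a smooth majorant whose Schwartz seminorms are $T^{O(1)}$. Harish-Chandra's normalized orbital integral on each Cartan subgroup is bounded, with all its derivatives, by Schwartz seminorms. His limit formula expresses the normalized integral over a singular semisimple class as a limit of such derivatives, with a constant depending only on the conjugacy class of the centralizer \cite[\S17]{HC}.

\begin{lem}\label{l:bez}
Let $e=\ord_\fp\fa$ and $Q=N\fp$. If the centralizer attached to $a$ is a Levi subgroup, then $\mu_{a,\fp}(U_\fp)\le CQ^{-en_a}$. If $\fp$ occurs in $g(a)$, then $\mu_{a,\fp}(U_\fp)\le CQ^{-1}$.
\end{lem}
\begin{proof}
Let $\varpi$ be a uniformizer at $\fp$. Over an extension $L/F_\fp$ of bounded degree we may identify $\bG$ with a Chevalley group, in such a way that $a=\chi(z)$ with $z$ in the split torus, and the elements of $U_\fp$ are integral and congruent to $1$ modulo $\varpi^e$. For $\fp\in S$ we use that a rational point of the building becomes hyperspecial over a finite extension. We then lose $O(1)$ in $e$, which is harmless.

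Let $M$ be the centralizer of $z$, and let $MN$ and $M\bar N$ be opposite parabolic subgroups. Every $L$-point of $\bG/MN$ is integral, and so lies in a Weyl translate of $\bar N(\OO_L)$. Hence any $x\in O_a(F_\fp)\cap U_\fp$ can be written as
$$x=wv\,zu\,v^{-1}w^{-1},\qquad w\in W,\quad v\in\bar N(\OO_L),\quad u\in N(L).$$
It follows that $z\equiv u\equiv1\pmod{\varpi^e}$. Let $t_1,\dots,t_{2n_a}\in\OO_L$ be the root coordinates of $v$ together with $\varpi^{-e}$ times those of $u$. The map $n\mapsto z^{-1}nzn^{-1}$ on $N$ has Jacobian of absolute value $|D(a)|^{1/2}$. On this chart we thus have
$$d\mu_{a,\fp}\asymp Q^{-en_a}|dt_1\wedge\dots\wedge dt_{2n_a}|.$$
Expand each $t_i$ in an $\OO_\fp$-basis of $\OO_L$, with coefficients $t_{ij}$. The last absolute value is at most the largest of the $|dt_{1j_1}\wedge\dots\wedge dt_{2n_aj_{2n_a}}|$. Each of the maps $(t_{ij_i})_i$ is algebraic of bounded degree and takes values in $\OO_\fp^{2n_a}$. By B\'ezout's theorem its fibers have $O(1)$ isolated points. By change of variables its Jacobian therefore has integral $O(1)$, which proves the first claim.

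For the second, write the symplectic space as $X'\oplus\ker(x-1)$, where $X'=\operatorname{im}(x-1)$ has dimension $2s$. On $X'$ the determinant of $x-1$ is a unit times $y_s$. Let $Y$ be the intersection of $X'$ with the standard self-dual lattice. Its dual $Y^*$ is the projection of that lattice to $X'$, so $(x-1)Y^*\subset Y$. The index $[Y^*:Y]$ is an even power of $Q$ and divides $Q$, so it is $1$. Thus $x$ is $U_\fp$-conjugate into $\mathrm{Sp}_{2s}(\OO_\fp)\times1$. The normalizing factors of $\mathrm{Sp}_{2n}$ and $\mathrm{Sp}_{2s}$ differ by $|y_s|^{n-s}\le Q^{-1}$, and the first claim for $\mathrm{Sp}_{2s}$ finishes the proof.
\end{proof}

\begin{prop}\label{p:upper}
If $|f|\ll\Xi1_{B_{T+O(1)}}$ and $a\in\Lambda\cap\cR$, then $J_a(f)\ll Vg(a)q^{-n_a+\eps}$. For regular $a$ this is $O(q^{b+\eps})$.
\end{prop}
\begin{proof}
Let $M$ be the centralizer of a rational point of $O_a$. An adelic orbit contains at most $|\ker^1(F,M)|$ rational classes, and the product of this number with the Tamagawa number of $M$ is bounded \cite{K1,K2}. Let $\tau$ be the Galois representation on the characters of $M$. It has no invariants, as $\bG$ is anisotropic. We get
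$$J_a(f)\ll V\mu_{a,\infty}(|f|)\,L(1,\tau)\prod_\fp L_\fp(1,\tau)^{-1}\mu_{a,\fp}(U_\fp).$$
If $\fp\notin S$ and $\fp\nmid\fa D(a)$, the integral points of $O_a$ form one orbit with reductive stabilizer \cite[Proposition 7.1]{K1}, and the local factor is $1+O(N\fp^{-2})$. At the other primes use Lemma \ref{l:bez}. The conductor of $\tau$ is $q^{O(1)}$, so $L(1,\tau)\ll q^\eps$ by Brauer induction and Siegel's theorem. Finally apply \eqref{e:arch}.
\end{proof}

\subsection{Regular classes}
For regular $a$ let $\mathbf T_a$ be the associated torus, $L_a\supset E$ its splitting field, and $\tau_a$ the representation of $\Gal(L_a/F)\subset W\rtimes\Delta$ on its characters. We call $a$ \emph{generic} if $\Gal(L_a/E)=W$. In type $C_n$ we require in addition that the quadratic field cut out by the parity of the number of sign changes be ramified outside $S$.

Let $\Phi_f(a)$ be the density of $\chi_*(f\,dg)$ with respect to $dy$. Let $w_\fp(a)$ be the density of the image of the probability measure of $U_\fp$ with respect to that of $\Lambda_\fp$. Both are defined at regular points by integration over the fiber, and we put $\Phi_f=0$ elsewhere. By construction, $w_\fp$ has mean $1$.

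The lowest weighted homogeneous part of the polynomial $D(y)$ has weight $2n_0$. In the coordinates $y_k/\varpi^{ed_k}$ of $\Lambda_\fp$, the polynomial $D/\varpi^{2en_0}$ therefore has Gauss norm $\asymp1$, and equal to $1$ if $\fp\notin S$. Rescale it to have Gauss norm $1$, and let $\nu_\fp(a)\geq0$ be its valuation at $a$.

\begin{lem}\label{l:w}
With $Q=N\fp$, the following hold.
\begin{enumerate}
\item $w_\fp(a)=1+O(Q^{-\eta})$ for all regular $a\in\Lambda_\fp$.
\item $w_\fp(a)=L_\fp(1,\tau_a)$ if $\fp\notin S$ and $\fp\nmid\fa D(a)$.
\item The set $\{\nu_\fp=k\}$ has relative measure $O(Q^{-\eta k})$ in $\Lambda_\fp$. It is a union of cosets of $\fp^{C(k+1)}\Lambda_\fp$, and $w_\fp$ is constant on each of them.
\end{enumerate}
\end{lem}
\begin{proof}
On the torus, the Jacobian of the $\chi_i$ is a constant multiple of the Weyl denominator. By Weyl's integration formula, the fiber measure of $\chi$ at a place $v$ is thus $|c_0|_v^{1/2}\mu_{a,v}$, for a fixed $c_0\in F^\times$. Hence $w_\fp\asymp Q^{en_0}\mu_{a,\fp}(U_\fp)\ll1$, which proves (1) for $\fp\in S$.

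For $\fp\notin S$, the quotient of $U_\fp$ by the next congruence subgroup is $\bG(\OO/\fp)$ if $e=0$, and $\mathfrak g(\OO/\fp)$ if $e>0$. The map $(y_k/\varpi^{ed_k})_k$ reduces to the adjoint quotient. This is smooth exactly at the regular elements, and the regular elements of a fiber form one geometric orbit \cite{St,Ko}. By the Lang--Weil estimate they contribute $1+O(Q^{-1/2})$ to $w_\fp$. In the situation of (2) there are no other elements, and Lang's theorem gives $w_\fp=Q^r/|\mathbf T_a(\OO/\fp)|$, as claimed.

To bound the elements with non-regular reduction, return to the proof of Lemma \ref{l:bez}. Every coset $zN$ contains regular elements, and likewise in the Lie algebra. So the reduction of $t=(t_i)$ is a zero of a nonzero polynomial of bounded degree, namely a minor of the differential of the adjoint quotient. As $\fp\notin S$, some iterated derivative $P$ of a lift of this polynomial satisfies $P(t)\equiv0$ and $\partial_iP(t)\not\equiv0$ modulo a uniformizer $\varpi_L$, for some $i$. Replace $t_i$ by the integral function $P/\varpi_L$ in the B\'ezout argument. This gains the factor $|\varpi_L|\le Q^{-\eta}$ and proves (1).

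The measure bound in (3) holds for any polynomial of bounded degree and Gauss norm $1$. The Gram determinant of the gradients of the $y_k$ is a constant multiple of $D$. Hence, where $\nu_\fp=k$, the differential of the rescaled map $U_\fp\to\Lambda_\fp$ has an $r\times r$ minor of valuation $O(k+1)$. By Hensel's lemma, each ball there of radius $Q^{-C(k+1)}$ maps with constant density onto a coset of a lattice containing $\fp^{C'(k+1)}\Lambda_\fp$.
\end{proof}

Put $w(a)=L(1,\tau_a)\prod_\fp w_\fp(a)/L_\fp(1,\tau_a)$. Almost all factors equal $1$.

\begin{lem}\label{l:stable}
If $a\in\Lambda$ is generic, then $J_a(f)=q^b\Phi_f(a)w(a)$.
\end{lem}
\begin{proof}
The pre-stabilization of Langlands and Kottwitz \cite[\S6, \S9]{K1} gives
$$J_a(f)=\sum_\kappa\int_{O_a(\mathbb A)}\kappa(\operatorname{obs}x)\,(f\otimes V1_{U(\fa)})(x)\,dx.$$
Here $dx$ is the Tamagawa measure, and $\kappa$ runs over the Galois invariants of the dual torus of $\mathbf T_a$. As $\prod_v|c_0|_v=1$, the term $\kappa=1$ is $q^b\Phi_f(a)w(a)$.

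The $W$-coinvariants of the coroot lattice vanish, except in type $C_n$, where they have order $2$. In that type, conjugation by a similitude at $\fp$ multiplies the nontrivial $\kappa(\operatorname{obs}x)$ by the value, at the multiplier, of the quadratic character in the definition of a generic point. Choose $\fp\notin S$ at which this character ramifies, and an integral similitude whose multiplier is a nonsquare unit. It preserves $U_\fp$ and the measure, and changes the sign of the term. So the term vanishes.
\end{proof}

\section{Averaging over the regular classes}\label{s:avg}
We call a subset of $\Lambda\cap\cR$ \emph{negligible} if it has $O(e^Tq^{-b-\eta})$ elements.

\subsection{Splitting fields}
\begin{lem}\label{l:sieve}
The non-generic points form a negligible set. So do the generic points with $L'\subset L_a$, uniformly in the nontrivial Galois extension $L'/E$.
\end{lem}
\begin{proof}
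Consider the primes $\fp\nmid\fa$, $\fp\notin S$, that split completely in $E$ and have norm at most $X=q^\eta$. Suppose a set avoids a fixed positive proportion of $\Lambda/\fp\Lambda$ for each of them. By Lemma \ref{l:equi} the residues at two such primes are independent up to $O(q^{-\eta})$. Chebyshev's inequality then shows that the set is negligible.

Counting points on the finite tori shows that the residues with Frobenius in a conjugacy class $\mathcal C\subset W$ have proportion $|\mathcal C|/|W|+O(N\fp^{-1})$. A non-regular point avoids all these residues. A point with $\Gal(L_a/E)\ne W$ avoids those of some class, since a proper subgroup misses a conjugacy class. If $L'\subset L_a$ corresponds to the normal subgroup $W'\ne W$, then $L'$ prescribes at each $\fp$ whether Frobenius lies in $W'$. This proves the second claim. It also handles the extra condition in type $C_n$, since only finitely many quadratic fields are unramified outside $S$.
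\end{proof}

\subsection{Artin $L$-functions}
\begin{prop}\label{p:artin}
Outside a negligible set, $a$ is generic and $L(s,\tau_a)$ is holomorphic and $O(q^\eps)$ for $\Re s\ge1-\eta$, $|\Im s|\le\log^2q$.
\end{prop}
\begin{proof}
Let $\Theta$ be the set of characters of $W\rtimes\Delta$ that are induced from a linear character of a subgroup $P$, nontrivial on $P\cap W$. They have no $W$-invariants. We first show that the character of the reflection representation lies in their span, following the idea of \cite{LS}.

Let $\phi$ be a class function orthogonal to $\Theta$. Nilpotent groups are monomial, so on any nilpotent subgroup $P$ the function $\phi$ is invariant under $P\cap W$. Taking $P$ cyclic shows that $\phi$ is constant on $W$. If the image of $g$ in $\Delta$ has prime order $p$, it shows that $\phi$ takes the same value at $g$ and at the $p$-part of $g$. Taking for $P$ a Sylow $p$-subgroup of $\langle g,W\rangle$, we see that $\phi$ is constant on $gW$. As $\Delta\subset S_3$, this covers all cosets. Thus $\phi$ is orthogonal to the reflection character, as required.

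For $\theta\in\Theta$ and generic $a$, the function $L(s,\theta_a)$ is an entire Hecke $L$-function of conductor $q^{O(1)}$. If $L_a\cap L_{a'}=E$, then $\theta_a\otimes\bar\theta_{a'}$ is a sum of monomial representations without invariants, so its $L$-function is entire too.

Fix $\theta$ and a small $\vartheta>0$. Let $\mathcal Z$ be the set of generic $a$ for which $L(s,\theta_a)$ has a zero with $\Re s\ge1-\vartheta$ and $|\Im s|\le\log^3q$. Let $\mathcal Z_0\subset\mathcal Z$ be a maximal subset whose fields meet pairwise in $E$. Write $1/L(s,\theta_a)=\sum c_a(\fn)N\fn^{-s}$. The series $\sum c_a(\fn)\overline{c_{a'}(\fn)}N\fn^{-s}$ is $L(s,\theta_a\otimes\bar\theta_{a'})$ times an Euler product that is $O(q^C)$ for $\Re s\ge3/4$. Hence for $a,a'\in\mathcal Z_0$,
$$\sum_\fn c_a(\fn)\overline{c_{a'}(\fn)}e^{-N\fn/X}\ll\begin{cases}X\log^CX&a=a',\\q^CX^{3/4}&a\ne a'.\end{cases}$$
Since $|\mathcal Z_0|\le q^C$, duality gives a constant $A$ such that for $X\ge q^A$,
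$$\sum_{a\in\mathcal Z_0}\Big|\sum_{X<N\fn\le2X}c_a(\fn)N\fn^{-s}\Big|^2\ll X^{2-2\Re s}\log^CX.$$
Put $R_a(s)=1-L(s,\theta_a)\sum_{N\fn\le q^A}c_a(\fn)N\fn^{-s}$. Summing dyadically, the vector $(R_a(s))_{a\in\mathcal Z_0}$ has norm $O(\log^Cq)$ on the line $\Re s=1+1/\log q$. It has norm $O((q|s|)^C)$ for $\Re s\ge1/2$. By the Phragm\'en--Lindel\"of principle, its norm is $O(q^{C\vartheta+\eps})$ for $|\Re s-1|\le2\vartheta$ and $|\Im s|\le2\log^3q$.

Each $R_a$ equals $1$ at a zero of $L(s,\theta_a)$. Integrating $\sum|R_a|^2$ over this rectangle and using subharmonicity, we get $|\mathcal Z_0|\ll q^{C\vartheta+\eps}$. By maximality and Lemma \ref{l:sieve}, the set $\mathcal Z$ is a union of $O(|\mathcal Z_0|)$ uniformly negligible sets. So it is negligible if $\vartheta$ is small enough.

For the remaining $a$, the Borel--Carath\'eodory and three circles theorems give $\log L(s,\theta_a)=o(\log q)$ for $\Re s\ge1-\vartheta/2$ and $|\Im s|\le\log^2q$, for all $\theta\in\Theta$. Finally, $\log L(s,\tau_a)$ is a fixed linear combination of these functions.
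\end{proof}

\subsection{The trivial representation}
\begin{prop}\label{p:main}
Let $f$ be a multiple of the indicator function of a set in a fixed semialgebraic family. Suppose that $|f|\ll\Xi1_{B_{T+O(1)}}$ and that $\chi(\operatorname{supp}f)\subset\cR$. Then
$$J(f)=\int_Gf+O(V^{1-\eta+C\delta}).$$
\end{prop}
\begin{proof}
By Propositions \ref{p:sing} and \ref{p:upper}, the singular classes contribute to the error term.

For regular $a$ put $\xi_\fp=w_\fp-1$ and $\xi_\fn=\prod_{\fp|\fn}\xi_\fp$, where $\fn$ always denotes a squarefree ideal. For $1\le Y\le q$ let
$$w_Y(a)=\sum_\fn\xi_\fn(a)e^{-N\fn/Y}.$$
By Lemma \ref{l:w}(1),(2) we have $w_Y(a)\ll q^\eps$. Moreover, $\sum\xi_\fn(a)N\fn^{-s}$ is $L(1+s,\tau_a)$ times an Euler product that is holomorphic and $O(q^\eps)$ for $\Re s\ge-\eta$. For generic $a$ its value at $0$ is $w(a)$. By Mellin inversion and Proposition \ref{p:artin}, we have $w(a)=w_Y(a)+O(q^\eps Y^{-\eta})$ outside a negligible set. On that set we use Proposition \ref{p:upper}. Since $\Phi_f\ll T^C$ by \eqref{e:arch}, Lemma \ref{l:stable} shows that the regular classes contribute
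\begin{equation}\label{e:reg}
\sum_\fn e^{-N\fn/Y}\,q^b\sum_{a\in\Lambda}\Phi_f(a)\xi_\fn(a)+O(e^Tq^\eps Y^{-\eta}).
\end{equation}
The functions $\Phi_f$ form a constructible family by \cite{CM}. So by Lemma \ref{l:equi} the term $\fn=\OO$ is $\int_Gf+O(e^Tq^{-\eta})$.

Now let $1<N\fn\le X$, where $X$ is a small fixed power of $q$. For an ideal $\mathfrak d$ supported on $\fn$, let $\Omega_{\mathfrak d}\subset\prod_{\fp|\fn}\Lambda_\fp$ be the set on which $\nu_\fp=\ord_\fp\mathfrak d$ for all $\fp|\fn$. Let $\Omega$ be the union of the $O(q^\eps)$ sets with $N\mathfrak d\le X$. By Lemma \ref{l:w}(3) and Rankin's trick, the complement of $\Omega$ has relative measure $O(q^\eps X^{-\eta})$.

The functions $1_{\Omega_{\mathfrak d}}$ and $\xi_\fn1_{\Omega_{\mathfrak d}}$ are periodic modulo $(\fn\mathfrak d)^C$, so Lemma \ref{l:equi} applies to them. Applied to the first, it shows that the points outside $\Omega$ form a negligible set. Since $\xi_\fn$ is $O(q^\eps)$ and has mean zero, applying it to the second gives
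$$q^b\sum_{a\in\Lambda}\Phi_f(a)\xi_\fn(a)\ll e^Tq^{-\eta},$$
with $\eta$ independent of $Y$. Take for $Y$ a power of $q$ so small that $Y^2\le\min(X,q^{\eta})$. The terms of \eqref{e:reg} with $N\fn>X$ are then exponentially small, and the other terms with $\fn\ne\OO$ sum to $O(e^Tq^{-\eta/2})$.
\end{proof}

\section{Construction of test functions}\label{s:test}
Write $h^*(g)=\overline{h(g^{-1})}$. Let $h\in C_c^\infty(G)$ be supported in $B_R$ and lie in a fixed finite set of left $K$-types. Then $h*h^*(g)=\langle h,\reg(g)h\rangle$. So by \eqref{e:CHH},
\begin{equation}\label{e:adm}
h*h^*/(CA^2)\ \text{ is $2R$-admissible},
\end{equation}
where $A$ bounds the $L^2$ norms of $h$ and of its first left derivatives, and $C$ depends on the $K$-types.

\begin{prop}\label{p:test}
Let $\pi\in\hat G$ and $0<\theta<1-2/p(\pi)$. There is a neighborhood $\mathfrak U$ of $\pi$ such that for every large $T$ there is a $T$-admissible $f$, with nonnegative trace in every unitary representation, and with $\tr\pi'(f)\gg_{\pi,\theta}e^{\theta T}$ for all $\pi'\in\mathfrak U$.
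\end{prop}
\begin{proof}
Choose $\theta<\theta'<1-2/p(\pi)$. We claim that some $K$-finite matrix coefficient $\phi$ of $\pi$ has $\|\phi\|_{L^2(B_R)}\ge e^{\theta'R}$ for arbitrarily large $R$.

To see this, let $\psi(g)$ be the Hilbert--Schmidt norm of $\pi(g)$ compressed to a finite set of $K$-types. It is bi-$K$-invariant. The vectors of these types are reproduced by a fixed test function, so $\psi(g)^2\ll\int_{B_1}\psi(gx)^2dx$. Averaging over $K$ on the left gives
$$\psi(g)^2\ll e^{-2|g|}\int_{B_{|g|+1}}\psi^2.$$
If the claim failed, every $K$-finite coefficient would be $O(e^{(\theta'-1)|g|})$. This would give $p(\pi)\le2/(1-\theta')$, which is false.

Let $h$ be $\bar\phi$ times a smooth bi-$K$-invariant cutoff between $B_R$ and $B_{R+1}$. Then $\|\pi(h)\|\gg e^{\theta'R}\|h\|_2$, while \eqref{e:CHH} gives $\|\reg(h)\|\ll\int|h|\Xi\ll R^C\|h\|_2$. Fix one large $R$, put $R_0=R+1$, and rescale $h$. We obtain
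$$\|\reg(h)\|=1,\qquad\|\pi(h)\|>e^{\theta R_0}.$$
The second inequality defines an open set $\mathfrak U\subset\hat G$.

Let $h_k=h*h^**h*\cdots$, with $k=\lfloor T/(2R_0)\rfloor$ factors. It is supported in $B_{T/2}$. The $L^2$ norms of $h_k$ and of its left derivatives are at most those of $h$. By \eqref{e:adm}, a fixed multiple $f$ of $h_k*h_k^*=(h*h^*)^{*k}$ is $T$-admissible, and $\tr\pi'(f)\gg\|\pi'(h)\|^{2k}\gg e^{\theta T}$ on $\mathfrak U$.
\end{proof}

\section{Proof of main Theorems}
\subsection{Proof of Theorem \ref{t:2}}
We may assume that $e^T=V^{1+\delta}$. Fix a semialgebraic choice of Cartan decomposition $g=k_1\exp(H)k_2$. For $0<t<1$, cut $K$ into pieces of diameter $O(t)$ by a grid in the matrix entries, and cut the Weyl chamber into cubes of side $t$. This covers $B_T$ by $O((T/t)^C)$ disjoint cells, taken from a fixed semialgebraic family.

For each cell $Z$ choose $g_Z\in Z$ and put $f_Z=\Xi(g_Z)1_Z$. Adding a dominant vector to the Cartan projection of $g_Z$, we find $H$ with $|H|=T+O(1)$ whose box $\cR$ contains $\chi(\bar Z)$. Thus Proposition \ref{p:main} applies to every $f_Z$. Since $f$ is admissible,
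$$\Big|f-\sum_Z\frac{f(g_Z)}{\Xi(g_Z)}f_Z\Big|\ll t\sum_Zf_Z.$$
The coefficients have modulus at most $1$, the measure $J$ is positive, and $\int\sum_Zf_Z\ll T^Ce^T$. Hence
$$J(f)-\int_Gf\ll(T/t)^CV^{1-\eta+C\delta}+t\,T^CV^{1+\delta}.$$
Take $t=V^{-\eta/(2C)}$. As $\eta$ and $C$ do not depend on $\delta$, the right side is $O(V^{1-\delta})$ when $\delta$ is small enough. The theorem now follows from \eqref{e:trace}.\qed

\subsection{Proof of Theorem \ref{t:1}}
Let $0<\theta<1-2/p(\fB)$. Cover $\fB$ by finitely many neighborhoods $\mathfrak U$ from Proposition \ref{p:test}, and apply Theorem \ref{t:2} to their test functions with $e^T=V^{1+\delta}$. All traces are nonnegative and $|f(1)|\le1$, so
$$\m(\fB\cap\mathfrak U,\Gamma(\fa))\,V^{(1+\delta)\theta}\ll V.$$
Sum over the cover, and take $\theta$ close to $1-2/p(\fB)$.\qed

\subsection{Proof of Corollary \ref{c:lift}}
We may assume that $R$ is large. Since $\vol(B_R)\gg e^{2R}$, by decreasing $R$ we may also assume that $e^{2R}\le V^{1+\delta}$. Let $h=\alpha*1_{B_{R-C}}*\alpha$, where $\alpha$ is a fixed smooth bi-$K$-invariant probability density of compact support. Put $k(x,y)=\sum_{\gamma\in\Gamma(\fa)}h(x^{-1}\gamma y)$. By \eqref{e:adm} and Theorem \ref{t:2},
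$$\iint_{(\Gamma(\fa)\bs G)^2}\Big|k(x,y)-\frac1V\int h\Big|^2dx\,dy=\sum_{\pi\ne1}\m(\pi,\Gamma(\fa))\tr\pi(h*h^*)\ll V\vol(B_R).$$
As $\int h\asymp\vol(B_R)$, the kernel vanishes on a proportion $O(V/\vol(B_R))$ of the pairs $(x,y)$.

Suppose that the class of $\gamma_0\in\Gamma$ does not meet $B_R$, and let $x,y$ lie in a bounded fundamental domain for $\Gamma$. If $C$ is large enough, normality of $\Gamma(\fa)$ gives $k(\gamma x,\gamma\gamma_0y)=0$ for all $\gamma\in\Gamma$. Distinct classes give disjoint sets of such pairs, each of proportion $[\Gamma:\Gamma(\fa)]^{-1}$. This proves the corollary.\qed

\end{document}
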